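\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cV{\mathcal{V}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\cI{\mathcal{I}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\bj{\mathbf{j}}
\def\bi{\mathbf{i}}
\def\Gr{\mathrm{Gr}}
\def\TGr{\mathbf{Gr}}
\def\gr{\mathrm{gr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title[Total positivity and quantum $K$-theory]{Grothendieck polynomials, total positivity\\ and quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
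Schur functions satisfy the Pl\"ucker relations, and their $K$-theoretic analogs do not.
We show that the corresponding inequalities survive.
Suppose that a product of two minuscule Pl\"ucker coordinates dominates a sum of such products, of the same weight, at all totally nonnegative points.
We prove that the same difference of Schubert classes has alternating signs in the equivariant $K$-homology of the affine Grassmannian, and hence in the equivariant quantum $K$-theory of the complete flag variety.
There is no restriction on the Lie type.
Special cases are log-supermodularity in quantum $K$-theory, for $K$-theoretic Schur $Q$-functions, and for Grothendieck polynomials with different descents.

\smallskip
\noindent \textbf{Keywords.} Grothendieck polynomials, total positivity, quantum $K$-theory, affine Grassmannian
\end{abstract}
\maketitle

\section{Introduction}

The stable Grothendieck polynomials $G_\lambda$ represent the structure sheaves of Schubert varieties in Grassmannians.
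They depend on a parameter $\beta$, which is $-1$ in $K$-theory, and they reduce to the Schur functions $s_\lambda$ at $\beta=0$.
Under the boson-fermion correspondence the $s_\lambda$ are the Pl\"ucker coordinates of a single vector.
Iwao~\cite{Iwao} obtained $G_\lambda$ and the dual polynomials $g_\lambda$ from the same formalism, by inserting an operator between consecutive fermions.
The insertion destroys the Pl\"ucker relations.
For instance $s_1s_{21}-s_2s_{11}-s_{22}=0$, whereas the Pieri rule gives
\begin{equation}\label{eq:example}
G_1G_{21}-G_2G_{11}-G_{22}=\beta G_{32}+\beta G_{221}+\beta^2G_{321}.
\end{equation}
The right hand side is not zero, but its coefficients are nonnegative.

For Schur functions, signs of this kind are governed by total positivity.
Inequalities between products of two minors of a totally nonnegative matrix were classified by Skandera~\cite{Ska}, and Rhoades--Skandera~\cite{RS} related them to Schur positivity.
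From this, Lam--Postnikov--Pylyavskyy~\cite{LPP} deduced that $s_{\lambda\vee\mu}s_{\lambda\wedge\mu}-s_\lambda s_\mu$ is Schur positive; see Speyer~\cite{Spe} for a recent strengthening.
Lam--Pylyavskyy~\cite{LP} conjectured an analog for Schur $Q$-functions, and Thomas--Yong~\cite[Conjecture 9.2]{TY} conjectured one for $G_\lambda$.
After partial results of Chan--Chen--Pak--Soskin~\cite{CCPS}, the Thomas--Yong conjecture for $G_\lambda$ was proved by Guo--Kang--Liu--Xiong~\cite{GKLX}, using the geometric Satake equivalence.
Theirs is the closest earlier work.

Our aim is a general principle behind these statements.
Theorem~\ref{thm:main} says that \emph{every} homogeneous inequality
\[
p_\lambda p_\mu\geq p_{\lambda_1}p_{\mu_1}+\dots+p_{\lambda_k}p_{\mu_k}
\]
between minuscule Pl\"ucker coordinates, valid at all totally nonnegative points, lifts to the equivariant $K$-homology of the affine Grassmannian.
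The group is arbitrary, and the two factors may come from different minuscule representations.
Besides \eqref{eq:example} and the Thomas--Yong inequality, we obtain:
\begin{enumerate}
\item The same inequalities in the equivariant quantum $K$-theory of the complete flag variety (Theorem~\ref{thm:QK}).
\item Log-supermodularity in the equivariant $K$-theory of every cominuscule flag variety, including the Lagrangian Grassmannian (Corollary~\ref{cor:comin}).
\item An inequality for products of Grothendieck polynomials in different numbers of variables (Corollary~\ref{cor:descents}).
\item The join--meet and sorting inequalities for the $K$-theoretic $Q$-functions $GQ_\lambda$ of Ikeda--Naruse~\cite{IN}, and the join--meet inequality for $g_\lambda$ (Section~\ref{sec:app2}).
\end{enumerate}

The proof degenerates a product of two Schubert varieties to a union of Mirkovi\'c--Vilonen cycles~\cite{MV,BKK}.
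Total positivity then becomes an inclusion between special fibers.
The difficulty is that an inclusion of cycles says nothing about the lower terms in $K$-theory.
Our main step is to show that the degeneration does not change the part $\mathrm{Gr}_F^0$ of cohomology.
It follows that each structure constant is, up to sign, a top-degree Hodge number of a slice of the special fiber, and such numbers increase under inclusion.
The slices are built as in the positivity theorems of Brion~\cite{Bri}, Anderson--Griffeth--Miller~\cite{AGM} and Kumar~\cite{Kum}.

\subsection{Organization of the paper}

Section~\ref{sec:plucker} states the main theorem and translates its hypothesis into an inclusion of special fibers.
Section~\ref{sec:local} describes the degeneration near each point; type $C$ needs a separate argument (\S\ref{sec:typeC}).
Section~\ref{sec:hodge} draws the Hodge-theoretic conclusion, and Section~\ref{sec:proof} completes the proof.
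Sections~\ref{sec:app1} and~\ref{sec:app2} contain the applications.

\section{Schubert classes and Pl\"ucker coordinates}\label{sec:plucker}

\subsection{Preliminaries}\label{sec:prelim}

Let $G$ be a simple complex group of adjoint type, with opposite Borel subgroups $B,B^-$, maximal torus $T=B\cap B^-$, Weyl group $W$, and simple roots $\alpha_1,\dots,\alpha_r$.
We write $e^\alpha\in R(T)$ for the class of the root space $\fg_\alpha$.
Consider the affine Grassmannian and its thick version,
\[
\Gr=G[z^{\pm1}]/G[z]\ \subset\ \TGr=G((z^{-1}))/G[z].
\]
The $T$-fixed points of $\Gr$ are the points $z^\nu$, for coweights $\nu$.
Put
\[
\cI=\{g\in G[z]: g(0)\in B\},\qquad \cI^-=\{g\in G[[z^{-1}]]: g(\infty)\in B^-\},
\]
and let $G_1\subset G[[z^{-1}]]$ be the kernel of evaluation at $\infty$.
The Schubert variety $X_\nu$ is the closure of $\cI z^\nu$.
The opposite cell $\Omega_\nu^\circ=\cI^-z^\nu$ has codimension $\dim X_\nu$ and is closed in the affine open set $U_\nu=z^\nu G_1G[z]/G[z]$.
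Its closure $\Omega_\nu$ is the union of the $\Omega^\circ_{\nu'}$ with $\nu'\succeq\nu$ in the Bruhat order.

Only finitely many cells will matter.
We tacitly restrict to an $\cI^-$-stable open set containing them and divide by a small congruence subgroup of $G_1$, so that $\TGr$ and $\cI^-$ may be treated as smooth and of finite type~\cite{KS}.
We use the following facts~\cite{KS,KuS,Kum}.
The varieties $X_\nu$ and $\Omega_\nu$ have rational singularities; indeed $\Omega_\nu$ is locally the product of a smooth variety and an open subset of a Richardson variety.
Also, the equivariant Euler characteristic of $\cO_{X_{\nu'}}\otimes^L\cO_{\Omega_\nu}$ is $1$ if $\nu'\succeq\nu$ and $0$ otherwise.

The classes $\cO_\nu=[\cO_{X_\nu}]$ form an $R(T)$-basis of the $K$-homology $K^T_*(\Gr)$.
Its Pontryagin product is determined, after localization, by $[z^\nu]\cdot[z^{\nu'}]=[z^{\nu+\nu'}]$; see \cite{LSS}.

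\subsection{The main theorem}

A dominant coweight $\omega\neq 0$ is \emph{minuscule} if $|\langle\omega,\alpha\rangle|\leq 1$ for all roots $\alpha$.
Then $X_\omega=Gz^\omega$ is a cominuscule flag variety, and its $B$-stable Schubert varieties are the $X_\lambda$ with $\lambda\in W\omega$.

Let $f_i$ be the lowering Chevalley generators of the Langlands dual group.
Its irreducible module $V(\omega)$ has a basis $\{v_\lambda:\lambda\in W\omega\}$ such that $f_iv_\lambda=v_{\lambda-\alpha_i^\vee}$ if $\langle\lambda,\alpha_i\rangle=1$, and $f_iv_\lambda=0$ otherwise.
An element $u$ is \emph{totally nonnegative} if it is a product of elements $\exp(af_i)$ with $a\geq0$.
The \emph{Pl\"ucker coordinate} $p_\lambda(u)$ is the coefficient of the lowest weight vector in $uv_\lambda$.
In type $A$ these are the flag minors of a totally nonnegative unitriangular matrix.

\begin{thm}\label{thm:main}
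Let $\omega,\omega'$ be minuscule.
Let $\lambda,\lambda_1,\dots,\lambda_k\in W\omega$ and $\mu,\mu_1,\dots,\mu_k\in W\omega'$ satisfy $\lambda_l+\mu_l=\lambda+\mu$ for all $l$.
Suppose that
\begin{equation}\label{eq:TP}
p_\lambda(u)p_\mu(u)\geq\sum_{l=1}^kp_{\lambda_l}(u)p_{\mu_l}(u)\quad\text{for all totally nonnegative }u.
\end{equation}
Put $N=\dim X_\lambda+\dim X_\mu$.
Then
\[
\cO_\lambda\cO_\mu-\sum_{l=1}^k\cO_{\lambda_l}\cO_{\mu_l}\ \in\ \sum_\nu(-1)^{N-\dim X_\nu}\,\NN[e^{\alpha_1}-1,\dots,e^{\alpha_r}-1]\,\cO_\nu .
\]
\end{thm}

Note that $N$ depends only on $\lambda+\mu$.

\subsection{The fusion family}

For $t\neq0$, the $G[z]$-orbit of $z^\omega(z-t)^{\omega'}$ in $\TGr$ is isomorphic to $X_\omega\times X_{\omega'}$.
An element $g\in G[z]$ acts on it by $(g(0),g(t))$, and the fixed point $(z^a,z^b)$ is $z^a(z-t)^b$.
Let $\cX\subset\TGr\times\AA^1$ be the closure of this family.
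It is projective over $\AA^1$, and its fiber $\cX_0$ has support $X_{\omega+\omega'}$~\cite{MV}.
The action of $G[z]$ factors through the smooth group scheme over $\AA^1$ with fibers $G(\CC[z]/(z(z-t)))$.
Let $\cB$ be the subgroup scheme defined in the same way by $B$.

Let $\cY=\cY_{\lambda\mu}\subset\cX$ be the closure of $X_\lambda\times X_\mu\times\Gm$, and let $Y=Y_{\lambda\mu}$ be its fiber at $t=0$.
The variety $\cY$ is flat over $\AA^1$ and $\cB$-stable.
It is also stable under the loop rotation $(g(z),t)\mapsto(g(c^{-1}z),ct)$.
Specialization is $R(T)$-linear and sends $[(z^a,z^b)]$ to $[z^{a+b}]$, so
\begin{equation}\label{eq:fusion}
[\cO_Y]=\cO_\lambda\cO_\mu .
\end{equation}

\subsection{Total positivity and the special fiber}

Write $v_\lambda v_\mu$ for the image of $v_\lambda\otimes v_\mu$ in the Cartan component $V(\omega+\omega')$, and put $f_i^{(m)}=f_i^m/m!$.
We quote the following from Baumann--Kamnitzer--Knutson, whose conventions differ from ours by the Chevalley involution.

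\begin{thm}[{\cite[\S\S5--7]{BKK}}]\label{thm:BKK}
The module $V(\omega+\omega')$ has a basis of weight vectors $b_Z$, indexed by the Mirkovi\'c--Vilonen cycles $Z\subset X_{\omega+\omega'}$ and containing the product of the two lowest weight vectors, with the following properties.
\begin{enumerate}
\item If $m$ is maximal with $f_i^mb_Z\neq0$, then $f_i^{(m)}b_Z$ belongs to the basis. For fixed $i$ and $m$ it determines $Z$.
\item If $v_\lambda v_\mu=\sum_Zc_Z(\lambda,\mu)b_Z$, then the cycle of $Y_{\lambda\mu}$ is $\sum_Zc_Z(\lambda,\mu)[Z]$.
\end{enumerate}
\end{thm}

Every weight $\nu$ of $V(\omega)\otimes V(\omega')$ satisfies $|\langle\nu,\alpha_i\rangle|\leq2$.
When $\langle\nu,\alpha_i\rangle\geq0$, put $m=\max(1,\langle\nu,\alpha_i\rangle)$ and call $f_i^{(m)}$ a \emph{maximal step} on the weight $\nu$.
By $\mathfrak{sl}_2$-theory, a vector $v$ of weight $\nu$ satisfies $f_i^{m+1}v=0$, and $f_i^mv\neq0$ whenever $f_iv\neq 0$.
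If $\langle\nu,\alpha_i\rangle<0$ then $f_iv=0$.

\begin{lemma}\label{lemma:steps}
For each $Z$ there is a product $f_Z$ of maximal steps such that, for every $v$ of the same weight as $b_Z$, the coefficient of $b_Z$ in $v$ is the coefficient of the lowest weight vector in $f_Zv$.
Moreover $c_Z(\lambda,\mu)\in\{0,1\}$, and \eqref{eq:TP} implies
\begin{equation}\label{eq:C}
c_Z(\lambda,\mu)\geq\sum_{l=1}^kc_Z(\lambda_l,\mu_l)\quad\text{for all }Z.
\end{equation}
\end{lemma}
\begin{proof}
If $b_Z$ is not the lowest weight vector, choose $i$ with $f_ib_Z\neq0$, and let $f_i^{(m)}$ be the maximal step.
By Theorem~\ref{thm:BKK}(1), it kills some basis vectors of this weight and maps the others injectively into the basis.
So the coefficient of $b_Z$ in $v$ equals that of $f_i^{(m)}b_Z$ in $f_i^{(m)}v$.
Iterating gives $f_Z=f_{i_s}^{(m_s)}\cdots f_{i_1}^{(m_1)}$.

A maximal step sends $v_\lambda\otimes v_\mu$ to zero or to a single vector $v_{\lambda'}\otimes v_{\mu'}$.
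Hence $c_Z(\lambda,\mu)\in\{0,1\}$.

Now take $v=v_\lambda v_\mu-\sum_l v_{\lambda_l}v_{\mu_l}$.
The coefficient of the lowest weight vector in $\exp(a_sf_{i_s})\cdots\exp(a_1f_{i_1})v$ is a polynomial in $a_1,\dots,a_s$.
By \eqref{eq:TP} it is nonnegative when all $a_j\geq0$.
Since the steps are maximal, it has no monomial lexicographically larger than $a_1^{m_1}\cdots a_s^{m_s}$.
The coefficient of that monomial is therefore nonnegative, which is \eqref{eq:C}.
\end{proof}

\begin{cor}\label{cor:inclusion}
If \eqref{eq:C} holds, then $Y_{\lambda_l\mu_l}\subset Y_{\lambda\mu}$ as sets, and the $Y_{\lambda_l\mu_l}$ have pairwise no common component.
\end{cor}

We will prove the conclusion of Theorem~\ref{thm:main} assuming only \eqref{eq:C}.

\section{Local structure of the fusion family}\label{sec:local}

\subsection{Attracting charts}\label{sec:charts}

Fix a coweight $\eta$ with $z^\eta\in\cX_0$.
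Then $|\langle\eta,\alpha\rangle|\leq2$ for all roots $\alpha$.
Put
\[
\fa=\bigoplus_{\langle\eta,\alpha\rangle=2}\fg_\alpha,\qquad B_\eta=B\cap Z_G(\eta),
\]
and let $R\subset G$ be the unipotent group whose roots are those with $\langle\eta,\alpha\rangle>0$.
We embed $\fa$ in $U_\eta$ by
\[
\xi\mapsto\exp(z\xi)z^\eta=z^\eta\exp(z^{-1}\xi).
\]
The image is the fiber over $z^\eta$ of the affine bundle $G[z]z^\eta\to Gz^\eta$.
By the Bruhat decomposition, every point of $\cX_0$ is $B$-conjugate to a point of $\fa$, for some $\eta$.

Let $\sigma$ be the $\Gm$-action $(g(z),t)\mapsto(\eta(c)g(c^{-2}z),c^2t)$.
It preserves $\cY$.
On $U_\eta\cong G_1$ it acts on $\fg_\alpha z^{-n}$ ($n\geq1$, including $\alpha=0$) with weight $2n-\langle\eta,\alpha\rangle$.
This weight is nonnegative, and it vanishes only on $\fa z^{-1}$.
Thus $\sigma$ contracts $U_\eta$ onto $\fa$.
The retraction $\pi:U_\eta\to\fa$ sends $z^\eta g$ to the $\fa$-component of the coefficient of $z^{-1}$ in $g$.
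It is $B_\eta$-equivariant, and
\begin{equation}\label{eq:pi}
\pi(\exp(z\xi)y)=\pi(y)+\xi,\qquad \pi^{-1}(0)=G_1Rz^\eta .
\end{equation}
For the second equality, conjugation by $z^\eta$ carries the root subgroups of $G_1$ other than those in $\fa z^{-1}$ into $G_1R$.
Conversely, $\sigma$ contracts $G_1Rz^\eta$ to $z^\eta$.
In particular $\pi^{-1}(0)$ is open in $G[[z^{-1}]]z^\eta$.

Identify $X_\omega\times X_{\omega'}$ with the fiber $\cX_1$, and put
\[
U=(X_\lambda\times X_\mu)\cap U_\eta,\qquad J=\overline{\pi(U)}\subset\fa .
\]
Assume $U\neq\emptyset$.
Since $\cY\cap(U_\eta\times\AA^1)$ is closed in $U_\eta\times\AA^1$ and is the closure of $\sigma(\Gm)U$, the action $\sigma$ contracts it onto $J=Y\cap\fa$.

Let $G'\supset T$ be the connected reductive group whose roots are those with $\langle\eta,\alpha\rangle$ even.
Then $\fa$ is the abelian nilradical of a cominuscule parabolic $P\subset G'$, and it is an open cell of $G'/P^-$.
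Let $R^-$ be the unipotent radical of $P^-$.
The Borel subgroup $B'=B_\eta R^-$ of $G'$ has an open orbit on $G'/P$ with stabilizer $B_\eta$.
Hence there is a $B'$-equivariant open embedding
\begin{equation}\label{eq:double}
R^-\times G'/P^-\cong B'\times^{B_\eta}G'/P^-\subset G'/P\times G'/P^- .
\end{equation}
The right hand side has finitely many $B'$-orbits (see \cite[\S2]{AP}).
So $J$ is the closure of a single $B_\eta$-orbit.

\subsection{The general fiber of the retraction}

\begin{prop}\label{prop:fiber}
The general fiber of $\pi:U\to J$ is irreducible and unirational.
\end{prop}
\begin{proof}
Let $\xi$ lie in the dense $B_\eta$-orbit of $J$, and let $H\subset B_\eta$ be its stabilizer.
Since $U$ is irreducible, $H$ permutes the components of $U\cap\pi^{-1}(\xi)$ transitively.

The set $\Delta=\cX_1\cap G[[z^{-1}]]z^\eta$ is locally closed and stable under the diagonal action of $G$.
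By \eqref{eq:pi}, the map $(x,x')\mapsto(x,e^{-\xi}x')$ identifies $U\cap\pi^{-1}(\xi)$, $H$-equivariantly, with an open subset of
\[
\Phi=\Delta\cap(X_\lambda\times e^{-\xi}X_\mu).
\]
Put $B''=e^{-\xi}Be^{\xi}$.
The group $B\cap B''$ is connected, acts on $\Phi$, and contains $H$.
So $H$ preserves each component of $\Phi$, and the fiber is irreducible.

Next, $\Phi$ is the image of a finite union of varieties of pairs $(B_1,B_2)$ of Borel subgroups in which the relative positions of $(B,B_1)$, $(B_1,B_2)$ and $(B_2,B'')$ are prescribed.
After choosing reduced words, such a variety consists of the galleries of a fixed type from $B$ to $B''$.
Stratify it by the positions of the chambers relative to $B''$.
Each stratum is an iterated Zariski locally trivial bundle with fibers $\AA^1$, $\Gm$ or a point, as in \cite{Deo}.
Hence every component of $\Phi$ is unirational.
\end{proof}

\subsection{The image of the retraction}

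\begin{prop}\label{prop:J}
The variety $J$ has rational singularities.
\end{prop}

If $G$ is simply laced, so is $G'$.
Achinger--Perrin~\cite[Theorem 1]{AP} proved that Borel orbit closures in a product of two cominuscule flag varieties of a simply laced group are normal, Cohen--Macaulay, and have a rational resolution.
The proposition then follows from \eqref{eq:double}.

If $G$ has type $B_n$, then either $\dim\fa\leq1$, or $\fa$ is the vector representation of $\Gm\times SO_{2n-1}$.
Its Borel orbit closures are linear spaces and quadric cones of rank at least $3$, and these have rational singularities.

Only type $C$ remains, since $E_8$, $F_4$ and $G_2$ have no minuscule coweights.

\subsection{Type $C$}\label{sec:typeC}

Here $\fa$ is a space of symmetric matrices, in which Borel orbit closures need not be normal.
We use a positivity argument over the reals to show that the bad ones do not occur.

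Let $E$ be the standard representation, with symplectic form $(\ ,\ )$ and its standard real structure.
Write $E=L\oplus L^-$, where the Lagrangians $L$ and $L^-$ are stable under $B$ and $B^-$.
We identify $X_\omega$ with the Lagrangian Grassmannian, so that $z^a$ is the negative eigenspace $V_a$ of $a$.
Let $E=E_{-1}\oplus E_0\oplus E_1$ be the eigenspace decomposition for $\eta$, and put $D=E_{-1}$.
An element $\xi\in\fa$ is a map $D\to E_1$, which we regard as the symmetric form $\xi(v,v')=(v,\xi v')$ on $D$.

The group $B_\eta$ acts on $D$ through the full stabilizer of a complete flag $D_\bullet$.
Put $A=D\cap L=D_m$, $C=D\cap L^-$ and $c=\dim C$.
The forms vanishing on $A\times D$ lie in $\mathrm{Lie}(B)$.
Since $\cY$ is $B[z]$-stable, \eqref{eq:pi} shows that $J$ is stable under translation by these forms.

\begin{lemma}\label{lemma:real}
The dense orbit of $J$ contains a real form $\xi$ that is positive semidefinite on $A$.
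\end{lemma}
\begin{proof}
For $p\in E$ with components $p_L$ and $p_{L^-}$, put $Q(p)=(p_L,p_{L^-})$.
On a Lagrangian $V$, the form $Q$ descends to $V/(V\cap L)$.
The unipotent radical of the stabilizer of $L$ lies in $B$, and it changes $Q$ by an arbitrary quadratic form in $p_{L^-}$.
So the real points $V\in X_\lambda$ with $Q|_V\leq0$ are Zariski dense, and so are the real points $V'\in X_\mu$ with $Q|_{V'}\geq0$.
Choose such a pair in $U$ for which $\xi=\pi(V,V')$ lies in the dense orbit.

Write $(V,e^{-\xi}V')=g(V_a,V_b)$ with $g\in G$.
As a point of $\cX_1$, this pair lies in $G_1gz^{a+b}$.
It also lies in $G_1Rz^\eta$, by \eqref{eq:pi}.
Taking limits under loop rotation gives $gz^{a+b}\in Rz^\eta$.
Since $V_a\cap V_b$ is the $(-1)$-eigenspace of $a+b$, it follows that $V\cap e^{-\xi}V'$ is an $R$-translate of $D$.
In particular it projects isomorphically onto $D$.

For real $v\in A$, let $p\in V\cap e^{-\xi}V'$ project to $v$.
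Then $p+\xi v\in V'$.
The vector $\xi v\in E_1$ pairs only with $D$-components, and the $D$-components of $p_L$ and $p_{L^-}$ are $v$ and $0$.
Therefore
\[
\xi(v,v)=Q(p+\xi v)-Q(p)\geq0. \qedhere
\]
\end{proof}

Fix this $\xi$.
For $i\leq m$ and $0\leq j\leq c$, put
\[
K_j=\{v\in A:\xi(v,D_{m+j})=0\},\qquad d_{ij}=\dim(D_i\cap K_j).
\]
Let $\Sigma\subset\fa$ be the set of all forms with the same numbers $d_{ij}$.

\begin{lemma}\label{lemma:Sigma}
We have $J=\overline\Sigma$.
\end{lemma}
\begin{proof}
The inclusion $J\subset\overline\Sigma$ holds because $\Sigma$ is $B_\eta$-stable.
Send a form in $\Sigma$ to the pair consisting of $K_0$ and the induced pairing $K_0\times D/A\to\CC$.
The $d_{ij}$ determine the Schubert cell of $K_0$ and the Bruhat cell of this pairing.
So $B_\eta$ acts transitively on the image, and it suffices to show that $J$ contains a dense subset of the fiber through $\xi$.

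Choose a real basis of $A$ adapted to both $D_\bullet$ and $K_0$, and let $A'$ be the span of the basis vectors outside $K_0$.
A form in the fiber is determined by its restriction to $A'\oplus C$, which is arbitrary subject to being nondegenerate on $A'$.
The Borel subgroup of $GL(A')$, the group $1+\mathrm{Hom}(C,A')$, and the translations above all preserve $J$ and the fiber.
The form $\xi$ is definite on $A'$, so its leading principal minors on $A'$ are nonzero.
These groups therefore carry $\xi$ to every form in the fiber with that property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:J} in type $C$]
Choose a basis of $C$ adapted to the flag, with coordinate functions $y_1,\dots,y_c$.
The numbers $d_{ij}$ of a form depend only on its restriction $u$ to $A$ and on its pairings $w_1,\dots,w_c\in A^*$ with this basis.
So $\Sigma=\Sigma'\times S^2C^*$ for a set $\Sigma'$ of tuples $(u,w_1,\dots,w_c)$.

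Consider the variety of isotropic flags $\Lambda_0\supset\dots\supset\Lambda_c$ in the symplectic space $D\oplus D^*$, where $\Lambda_0$ is Lagrangian and $\Lambda_j$ has codimension $j$ in it.
On an open cell, $\Lambda_0$ is the graph of a symmetric form $s$ on $D$, and $\Lambda_j$ is cut out in $\Lambda_0\cong D$ by $\ell_1=\dots=\ell_j=0$, where
\[
\ell_j=y_j+\sum_{j'>j}a_{jj'}y_{j'}+w_j,\qquad w_j\in A^*.
\]
The data $s$, $a_{jj'}$, $w_j$ are free coordinates on this cell.
With $u=s|_A$, we have
\[
\Lambda_j\cap(D_i\oplus C^*)\cong\{v\in D_i: u(v,A)=0,\ w_1(v)=\dots=w_j(v)=0\}.
\]
Thus the locus where these intersections have dimensions $d_{ij}$ meets the cell in $\Sigma'$ times an affine space.
This locus is stable under the parabolic subgroup fixing the isotropic flag $D_\bullet\oplus C^*$, so the components of its closure are Schubert varieties.
By Lemma~\ref{lemma:Sigma}, $\overline{\Sigma'}$ is irreducible.
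Up to affine factors, $J$ is therefore an open subset of a Schubert variety, and it has rational singularities.
\end{proof}

\section{Specialization of the Hodge piece $\mathrm{Gr}_F^0$}\label{sec:hodge}

\subsection{Negligible complexes}

We work in the derived category of mixed Hodge modules~\cite{Sai}; see \cite[\S4]{KeS} for a summary.
Write $\gr^p=\mathrm{Gr}^p_F\mathrm{DR}$, indexed so that $\gr^p\QQ_V=\Omega^p_V[-p]$ for smooth $V$.
This functor commutes with proper direct images, and duality exchanges $p$ and $-p$.
If $V$ has rational singularities, then it is Du Bois, so $\gr^0\QQ_V=\cO_V$~\cite{Kov,Sai2}.
Call a complex $M$ \emph{negligible} if $\gr^pM=0$ for all $p\leq0$.

\begin{lemma}\label{lemma:negl}
Negligible complexes are stable under cones and under $f^*$, $f_*$, $f_!$.
A complex is negligible if and only if all its stalks are.
\end{lemma}
\begin{proof}
For cones, proper direct images and smooth pullbacks this follows directly from the definition.
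On a smooth ambient variety, the first nonzero graded piece of the de Rham complex is the first nonzero step of the Hodge filtration.
So $M$ is negligible exactly when $F_0=0$ on the right $\mathcal D$-modules underlying the cohomology of its dual.

Let $j$ be the inclusion of the complement of a divisor.
The Hodge filtrations on $j_*$ and $j_!$ are generated by the intersections of the sheaves $j_*F_p$ with the $V$-filtration, so both functors preserve this condition.
\v{C}ech complexes give the same for all open immersions, and the localization triangle gives it for closed pullbacks.
This proves the first claim.

For the second, $M$ is an iterated extension of extensions by zero of variations of mixed Hodge structure, and for these the condition is pointwise.
\end{proof}

\begin{lemma}\label{lemma:kollar}
Let $\pi:U\to J$ be a dominant morphism of quasi-projective varieties with rational singularities, whose general fiber is irreducible and unirational.
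Then the cone of $\QQ_J\to\pi_*\QQ_U$ is negligible.
\end{lemma}
\begin{proof}
Suppose first that $U$ is smooth.
Extend $\pi$ to a projective morphism $\overline\pi:\overline U\to J$, with $\overline U$ smooth and normal crossing boundary.
Both complexes have $\gr^p=0$ for $p<0$.
The logarithmic de Rham complex gives $\gr^0\pi_*\QQ_U=R\overline\pi_*\cO_{\overline U}$.
The general fiber of $\overline\pi$ is connected and has $H^{i}(\cO)=0$ for $i>0$.
Koll\'ar's theorem~\cite[Theorem 7.1]{Kol}, applied over a resolution of $J$, gives $R\overline\pi_*\cO_{\overline U}=\cO_J=\gr^0\QQ_J$.

In general, apply this to a resolution $\widetilde U\to U$ and to $\widetilde U\to J$, and use Lemma~\ref{lemma:negl}.
\end{proof}

Put $h^i(V)=\dim\mathrm{Gr}_F^0H^i_c(V)$.
The Euler characteristic $\chi_0(V)=\sum_i(-1)^ih^i(V)$ is additive over locally closed decompositions.

\begin{lemma}\label{lemma:h}
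We have $h^i(V)=0$ for $i>\dim V$.
If $V$ is projective with rational singularities, then $\chi_0(V)=\chi(\cO_V)$.
If $V$ is affine of pure dimension $d$ with rational singularities, then $h^i(V)=0$ for $i\neq d$.
\end{lemma}
\begin{proof}
If $\overline V$ is smooth and projective and $\partial$ is a normal crossing divisor, then $\mathrm{Gr}_F^0H^i_c(\overline V\setminus\partial)=H^i(\overline V,\cO(-\partial))$.
The first claim follows by induction on dimension.
The second follows from $\gr^0\QQ_V=\cO_V$.

For the third, Lemma~\ref{lemma:kollar} lets us replace $V$ by a resolution $\overline V\setminus\partial$.
We may assume that $\partial$ is the support of the pullback of the hyperplane at infinity, which is nef and big.
Kawamata--Viehweg vanishing gives $H^i(\overline V,\cO(-\partial))=0$ for $i<d$.
\end{proof}

\subsection{The key proposition}

For an even integer $e>0$, let $\cY^{(e)}$ be the base change of $\cY$ by $t=s^e$.
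Let $j$ be the inclusion of the open set $\{s\neq0\}$.

\begin{prop}\label{prop:key}
The cone of $\QQ_{\cY^{(e)}}\to j_*\QQ$ is negligible.
\end{prop}
\begin{proof}
The cone is $B$-equivariant and supported on $Y$.
By \S\ref{sec:charts} and Lemma~\ref{lemma:negl}, it suffices to restrict it to $J=Y\cap\fa$ for each $\eta$.

The action $\sigma(c)^{e/2}$ lifts to $\cY^{(e)}$, with weight one on $s$.
It contracts the affine open set $\cY^{(e)}\cap(U_\eta\times\AA^1)$ onto $J$.
It also identifies the part $s\neq0$ of this set with $U\times\Gm$, compatibly with $\pi$.
By the contraction lemma for equivariant complexes~\cite{Bra},
\[
(j_*\QQ)|_J\cong\pi_*j_*\QQ\cong\pi_*\QQ_U\oplus\pi_*\QQ_U(-1)[-1].
\]
The second summand is negligible.
The cone of $\QQ_J\to\pi_*\QQ_U$ is negligible by Propositions~\ref{prop:fiber} and~\ref{prop:J} and Lemma~\ref{lemma:kollar}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

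Expand
\[
\cO_\lambda\cO_\mu=\sum_\nu c^\nu\cO_\nu,\qquad c^\nu=\sum_{\bj\in\NN^r}c^\nu_\bj\prod_i(1-e^{\alpha_i})^{j_i},
\]
where the second sum is a formal power series for the moment.
We will express $c^\nu_\bj$ as a Hodge number.

\subsection{Slices}

Following \cite{AGM}, put $\PP^\bj=\PP^{j_1}\times\dots\times\PP^{j_r}$.
It is the union of the standard cells $\AA^\bi$ with $\bi\leq\bj$.
Take the $T$-torsor on $\PP^\bj$ that turns $\fg_{-\alpha_i}$ into the $i$-th hyperplane bundle.
For a $T$-scheme $S$, let $S_\bj\to\PP^\bj$ be the associated bundle.
The element $1-e^{\alpha_i}$ becomes the class of a hyperplane.

Put $\cN=\mathfrak n^-\oplus z\mathfrak n^-$, where $\mathfrak n^-$ is the nilradical of $\mathrm{Lie}(B^-)$.
The vector bundle $\cN_\bj$ is globally generated; let $\Gamma$ be its space of sections.
For $\gamma\in\Gamma$ and a $\cB$-stable closed subvariety $\cZ\subset\cX$, define
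\[
\cV(\cZ)=\{(p,y)\in\cZ_\bj:\ \exp(\gamma(p))\,y\in(\Omega_\nu)_\bj\}.
\]
It is projective over $\AA^1$.
Let $\cV^\circ(\cZ)$ be the open subset where $p\in\AA^\bj$ and $\exp(\gamma(p))y$ lies in $\Omega^\circ_\nu$.
Subscripts $t$ will denote fibers over $\AA^1$.

\begin{lemma}\label{lemma:transv}
Let $\mathcal W\to\Gamma$ be the family of all the $\cV(\cZ)$.
Then $\mathcal W$ is covered by smooth maps from varieties that are also smooth over $\cZ\times\Omega_\nu\times\PP^\bj$.
These maps are compatible with $t$ and with the cells of $\Omega_\nu$ and $\PP^\bj$.

For general $\gamma$, the slice $\cV(\cZ)$ is a Tor-independent intersection, and it is empty or of pure dimension $\dim\cZ+|\bj|-\dim X_\nu$.
\end{lemma}
\begin{proof}
Consider the map
\[
\cI^-\times\cN\times(\cB\times_{\AA^1}\cZ)\to\TGr\times\cZ,\qquad (h,n,b,y)\mapsto(h\exp(n)by,\ y).
\]
For each $t$, the products $\exp(n)b$ fill the big cell of $G(\CC[z]/(z(z-t)))$.
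Also $\mathrm{Lie}(\cI^-)+\fg[z]=\fg((z^{-1}))$.
So the map is a family of submersions over $\cZ$, and hence is smooth.

The substitution $y'=by$ identifies the preimage of $\Omega_\nu\times\cZ$ with $\cI^-\times\cB\times_{\AA^1}\mathcal W'$, where $\mathcal W'=\{(n,y'):\exp(n)y'\in\Omega_\nu\}$.
The evaluation map $\Gamma\times\PP^\bj\to\cN_\bj$ is smooth, so $\mathcal W$ is smooth over $\mathcal W'_\bj$.
This proves the first claim, and shows that $\mathcal W$ is a Tor-independent intersection of the expected dimension.
The rest follows from generic flatness over $\Gamma$.
\end{proof}

\subsection{Structure constants as Hodge numbers}

\begin{prop}\label{prop:hodge}
Put $d=N+|\bj|-\dim X_\nu$ and $\cV=\cV(\cY)$.
For very general $\gamma$,
\[
c^\nu_\bj=(-1)^d\,h^d(\cV^\circ_0).
\]
\end{prop}
\begin{proof}
\emph{The general fiber.}
Let $t$ be general.
By Lemma~\ref{lemma:transv} and generic smoothness applied to a resolution of $\mathcal W$, the fiber $\cV_t$ has rational singularities and pure dimension $d$, or is empty.

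Since $\cY$ is flat and projective over $\AA^1$, the Euler characteristic of the derived intersection defining $\cV_t$ does not depend on $(\gamma,t)$.
At $(\gamma,t)=(0,0)$ it is computed by \eqref{eq:fusion} and \S\ref{sec:prelim}.
Thus
\[
\chi_0(\cV_t)=\chi(\cO_{\cV_t})=\sum_{\nu'\succeq\nu,\ \bi\leq\bj}c^{\nu'}_\bi .
\]
The same identity holds for every $(\nu',\bi)$ in the sum, with $\gamma$ restricted to $\PP^\bi$.
Additivity of $\chi_0$ and M\"obius inversion give $c^\nu_\bj=\chi_0(\cV^\circ_t)$.

After trivializing the torsor over $\AA^\bj$ and translating by $\exp\gamma$, the variety $\cV^\circ_t$ is closed in the affine variety $\AA^\bj\times(\cX_t\cap U_\nu)$.
By Lemma~\ref{lemma:h}, $c^\nu_\bj=(-1)^dh^d(\cV^\circ_t)$.

\emph{The special fiber.}
Choose an even $e$ such that, after the base change $t=s^e$, the groups $H^*_c(\cV^\circ_t)$ have unipotent monodromy around $s=0$.
Let $M$ be the extension by zero of $\QQ$ from $\cV^\circ$ to $\cV$, after this base change.

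We claim that the cone of $M\to j_*j^*M$ is negligible.
On the base change of $\mathcal W$, the corresponding cone is, in the smooth topology, the external product of the cone in Proposition~\ref{prop:key} with the extension by zero of $\QQ$ from the cell $\Omega^\circ_\nu\times\AA^\bj$.
It is negligible by Lemma~\ref{lemma:negl}.
Generic base change gives the claim for general $\gamma$.
A very general $\gamma$ works for all $e$ simultaneously.

Let $K$ be the direct image of $M$ on the $s$-line.
By properness, the cone of $K\to j_*j^*K$ is negligible.
The stalk of $K$ at $0$ is $H^*_c(\cV_0^\circ)$.
The stalk of $j_*j^*K$ at $0$ is the homotopy fiber of the logarithm of monodromy $\psi K\to\psi K(-1)$, where $\psi K$ is the limit mixed Hodge structure on $H^*_c(\cV^\circ_t)$.
The latter has the same Hodge numbers $\dim\mathrm{Gr}_F^p$ as $H^*_c(\cV^\circ_t)$.
They vanish for $p<0$, so $\mathrm{Gr}_F^0\psi K(-1)=0$.
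Therefore $h^d(\cV_0^\circ)=h^d(\cV^\circ_t)$.
\end{proof}

\subsection{Comparison of the special fibers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:steps} we may assume \eqref{eq:C}.
Fix $\nu$ and $\bj$, and use one very general $\gamma$ for all the pairs.
Put $S=\cV^\circ(Y_{\lambda\mu})$ and $S_l=\cV^\circ(Y_{\lambda_l\mu_l})$.
These are the special fibers occurring in Proposition~\ref{prop:hodge}.

By Corollary~\ref{cor:inclusion}, the $S_l$ are closed in $S$.
Apply Lemma~\ref{lemma:transv} to the components of the special fibers and of their intersections, all of which are $\cB$-stable.
It shows that $\dim S\leq d$, and that $\dim(S_l\cap S_{l'})<d$ for $l\neq l'$.
By the first part of Lemma~\ref{lemma:h}, the long exact sequence of a closed subset and the Mayer--Vietoris sequence give surjections
\[
\mathrm{Gr}_F^0H^d_c(S)\twoheadrightarrow\mathrm{Gr}_F^0H^d_c\Big(\bigcup_lS_l\Big)\twoheadrightarrow\bigoplus_l\mathrm{Gr}_F^0H^d_c(S_l).
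\]
By Proposition~\ref{prop:hodge}, the coefficient of $\cO_\nu$ in $\cO_\lambda\cO_\mu-\sum_l\cO_{\lambda_l}\cO_{\mu_l}$ is
\[
(-1)^{N-\dim X_\nu}\sum_\bj a_\bj\prod_i(e^{\alpha_i}-1)^{j_i},\qquad a_\bj=h^d(S)-\sum_lh^d(S_l)\geq0 .
\]

It remains to see that the sum is finite.
It is the Taylor series of a Laurent polynomial in the $e^{\alpha_i}$.
Setting every $e^{\alpha_i}=1+x$ gives a Laurent polynomial in $1+x$ with nonnegative Taylor coefficients.
By Pringsheim's theorem it has no pole at $x=-1$, so it is a polynomial.
As the $a_\bj$ are nonnegative, only finitely many are nonzero.
\end{proof}

\section{Application 1: quantum $K$-theory}\label{sec:app1}

\subsection{The complete flag variety}

Let $\cO^w\in QK_T(G/B^-)$ be the class of $\overline{BwB^-}/B^-$, which has codimension $\ell(w)$.
Write a coweight as $\nu=w_\nu\nu^+$, with $\nu^+$ dominant and $w_\nu$ of minimal length.
Then $\dim X_\nu=\langle\nu^+,2\rho\rangle-\ell(w_\nu)$.
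For $\lambda\in W\omega$, the class $\cO^\lambda:=\cO^{w_\lambda}$ is the pullback of the class of $X_\lambda$ under $G/B^-\to X_\omega$.

The $K$-theoretic Peterson theorem, conjectured in \cite{LLMS} and proved in \cite{Kato,CL}, says that
\begin{equation}\label{eq:Peterson}
\cO_\nu\mapsto q^{-\nu^+}\cO^{w_\nu}
\end{equation}
is an $R(T)$-algebra map to the localized quantum $K$-ring.
(We use $G/B^-$ so that Schubert varieties are $B$-stable on both sides.)
It is usually stated for $\nu$ in the coroot lattice.
For dominant $\kappa$, convolution gives $\cO_\nu\cO_\kappa=\cO_{\nu+w_\nu\kappa}$.
Multiplying by such classes moves any factor to the coroot lattice, so \eqref{eq:Peterson} is multiplicative for all coweights.

\begin{thm}\label{thm:QK}
Assume \eqref{eq:TP}, or only \eqref{eq:C}, and put $n=\ell(w_\lambda)+\ell(w_\mu)$.
Then in $QK_T(G/B^-)$,
\[
\cO^\lambda\star\cO^\mu-\sum_l\cO^{\lambda_l}\star\cO^{\mu_l}\ \in\ \sum_{w,\delta}(-1)^{\ell(w)-n}\,\NN[e^{\alpha_1}-1,\dots,e^{\alpha_r}-1]\,q^\delta\cO^w .
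\]
\end{thm}
\begin{proof}
Apply \eqref{eq:Peterson} to Theorem~\ref{thm:main}, and multiply by $q^{\omega+\omega'}$.
The degree $\delta=\omega+\omega'-\nu^+$ lies in the coroot lattice, so $\langle\delta,2\rho\rangle$ is even.
Hence $N-\dim X_\nu\equiv\ell(w_\nu)-n\pmod 2$.
\end{proof}

\begin{rem}
Setting $q=0$ gives the corresponding statement in $K_T(G/P)$ for every flag variety on which the classes are defined.
We make no claim for the quantum $K$-ring of a partial flag variety, nor about the converse of Theorem~\ref{thm:main}.
\end{rem}

\subsection{Log-supermodularity}

Say that a pair $(\lambda',\mu')$ is an \emph{$i$-descendant} of $(\lambda,\mu)$ if both $\lambda-\lambda'$ and $\mu-\mu'$ belong to $\{0,\alpha_i^\vee\}$.

\begin{lemma}\label{lemma:operation}
Let $\theta$ be a map from $W\omega\times W\omega'$ to itself that preserves $\lambda+\mu$ and takes $i$-descendants to $i$-descendants, for all $i$.
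Then $c_Z(\theta(\lambda,\mu))\geq c_Z(\lambda,\mu)$ for all $Z$.
\end{lemma}
\begin{proof}
The vector $f_i^{(m)}(v_\lambda\otimes v_\mu)$ is the sum of the $v_{\lambda'}\otimes v_{\mu'}$ over the $i$-descendants of weight $\lambda+\mu-m\alpha_i^\vee$.
If $c_Z(\lambda,\mu)=1$, the steps of $f_Z$ therefore lead from $(\lambda,\mu)$ through descendants to the lowest pair.
Applying $\theta$ gives such a chain starting at $\theta(\lambda,\mu)$.
Now use Lemma~\ref{lemma:steps}.
\end{proof}

The set $W\omega$ is a distributive lattice~\cite{Pro}.
Its join and meet are the coordinatewise maximum and minimum in the basis of simple coroots.
The map $\theta(\lambda,\mu)=(\lambda\vee\mu,\lambda\wedge\mu)$ satisfies the hypothesis of Lemma~\ref{lemma:operation}.

\begin{cor}\label{cor:comin}
Let $X_\omega$ be any cominuscule flag variety, and let $\lambda,\mu\in W\omega$.
Then
\[
\cO^{\lambda\vee\mu}\star\cO^{\lambda\wedge\mu}-\cO^\lambda\star\cO^\mu
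\]
has the alternating signs of Theorem~\ref{thm:QK}.
So does the corresponding difference in $K_T(X_\omega)$.
\end{cor}

\subsection{Different descents}

For finite sets $I,I'$ of positive integers with $k=|I|\geq l=|I'|\geq1$, define sets $I\vee I'$ and $I\wedge I'$, of sizes $k$ and $l$, by
\[
|(I\vee I')\cap[i]|=\max(|I\cap[i]|,|I'\cap[i]|),\quad
|(I\wedge I')\cap[i]|=\min(|I\cap[i]|,|I'\cap[i]|),
\]
where $[i]=\{1,\dots,i\}$.
For $I=\{i_1<\dots<i_k\}$, put $G_I=G_{(i_k-k,\dots,i_1-1)}(x_1,\dots,x_k)$.
This is the Grothendieck polynomial $\mathfrak G_w$ of a permutation $w$ with no descent other than $k$.

\begin{cor}\label{cor:descents}
The difference $G_{I\vee I'}G_{I\wedge I'}-G_IG_{I'}$ is an $\NN[\beta]$-linear combination of Grothendieck polynomials $\mathfrak G_w$.
\end{cor}
\begin{proof}
Take $G=PGL_n$ with $n$ large, and identify subsets with weights of exterior powers.
Subtracting $\alpha_i^\vee$ lowers $|I\cap[i]|$ by one and fixes the other counts, so Lemma~\ref{lemma:operation} applies.
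Set $q=0$ and $e^{\alpha_i}=1$ in Theorem~\ref{thm:QK}.
This is the claim for $\beta=-1$, and homogeneity restores $\beta$.
\end{proof}

\section{Application 2: $K$-theoretic symmetric functions}\label{sec:app2}

In this section $\lambda$ and $\mu$ are partitions, and $\vee$ and $\wedge$ are union and intersection of diagrams.

\subsection{The functions $G_\lambda$, $GP_\lambda$ and $GQ_\lambda$}

These functions represent the Schubert classes of Grassmannians, maximal orthogonal Grassmannians and Lagrangian Grassmannians, respectively~\cite{IN}.
For strict partitions $\lambda$ and $\mu$, list all their parts in weakly decreasing order.
Let $\mathrm{sort}_1$ and $\mathrm{sort}_2$ consist of the parts in odd and in even positions.
Both are strict.

\begin{cor}
For strict partitions $\lambda$ and $\mu$, both
\[
GQ_{\lambda\vee\mu}GQ_{\lambda\wedge\mu}-GQ_\lambda GQ_\mu
\quad\text{and}\quad
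GQ_{\mathrm{sort}_1}GQ_{\mathrm{sort}_2}-GQ_\lambda GQ_\mu
\]
lie in $\sum_\nu\NN\beta^{|\nu|-|\lambda|-|\mu|}GQ_\nu$.
The first statement also holds for $GP$, and for $G$ with ordinary partitions.
\end{cor}
\begin{proof}
The join--meet statements follow from Corollary~\ref{cor:comin} in large rank.

In type $C_n$, the weight corresponding to $\lambda$ is $\omega-\sum_ia_i\alpha_i^\vee$, where $a_i$ is the number of parts of $\lambda$ that are at least $n+1-i$.
Sorting replaces each pair of coordinates $(a_i,b_i)$ by $(\lceil\frac{a_i+b_i}2\rceil,\lfloor\frac{a_i+b_i}2\rfloor)$.
So Lemma~\ref{lemma:operation} and Theorem~\ref{thm:QK} apply.
\end{proof}

The statement for $G$ is the theorem of \cite{GKLX}.

\begin{example}
The relation $p_{13}p_{24}=p_{12}p_{34}+p_{14}p_{23}$ is an instance of \eqref{eq:TP} with $k=2$.
Placed in a large Grassmannian, it accounts for the signs in \eqref{eq:example}.
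\end{example}

\subsection{The dual polynomials $g_\lambda$}

\begin{cor}
We have $g_{\lambda\vee\mu}g_{\lambda\wedge\mu}-g_\lambda g_\mu\in\sum_\nu\NN\beta^{|\lambda|+|\mu|-|\nu|}g_\nu$.
\end{cor}
\begin{proof}
Put $\beta=-1$, take $G=PGL_n$ with $n$ large, and forget the torus action.
Length zero elements of the extended affine Weyl group permute the Schubert varieties and the components of $\Gr$.
On $K$-homology they act as multiplication by classes of points.
So we may move all classes to the neutral component.

There, by \cite{LSS}, the boundary ideal sheaves of the Schubert varieties of small dimension correspond to the $g_\kappa$.
The structure sheaves therefore correspond to the sums $\sum_{\kappa'\subset\kappa}g_{\kappa'}$.
Takigiku~\cite{Tak} proved that $g_\kappa\mapsto\sum_{\kappa'\subset\kappa}g_{\kappa'}$ is a ring automorphism, so the two bases have the same structure constants.
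Now apply Theorem~\ref{thm:main}, under the hypothesis \eqref{eq:C} supplied by Lemma~\ref{lemma:operation}.
\end{proof}

\end{document}
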